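# Global solutions of the Bogoliubov–de Gennes equations with zero-range interaction in two and three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Cauchy problem for the time-dependent Bogoliubov–de Gennes equations of a Fermi gas with renormalized contact interaction, for every scattering length and without spatial symmetry or smallness assumptions. In two dimensions every state with finite particle number has a unique global evolution. In three dimensions such a state has a unique local evolution, which is global if the renormalized energy is finite. The finite-energy solutions are the limits of Hartree–Fock–Bogoliubov solutions with short-range potentials, and the direct and exchange terms disappear in the limit. The gap is determined only implicitly, through an unbounded operator which is non-local in time and independent of the state. Adapting a method developed for the semiclassical Einstein equation, we invert this operator and obtain a fixed point equation. In two dimensions the operator is logarithmic, and the smallness of its retarded inverse on short intervals overcomes the critical scaling of the problem.

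## 1 Introduction

The mean-field theory of the crossover from Cooper pairs to molecules in a dilute Fermi gas rests on the Bogoliubov–de Gennes (BdG) equations with contact interaction [12, 16, 18]. A spin-singlet quasi-free state in $\mathbb R^d$ is given by a one-particle density matrix $\gamma(x,y)$ and a pair wave function $\alpha(x,y)$. With $h=-\frac12\nabla^2$, they evolve according to

$$
\begin{aligned}
i\partial_t\gamma&=[h,\gamma]+\Delta\bar\alpha-\alpha\bar\Delta,\\
i\partial_t\alpha&=h\alpha+\alpha h+\Delta-\gamma\Delta-\Delta\bar\gamma ,
\end{aligned}\tag{1}
$$

where the gap $\Delta(t,x)$ acts by multiplication. Formally, $\Delta(x)$ is a multiple of $\alpha(x,x)$. For $d=2,3$ this value is infinite, because the source $\Delta(x)\delta(x-y)$ makes $\alpha$ singular on the diagonal. After renormalization (see [6, 7, 18]) the relation becomes the Bethe–Peierls condition: as $r\to0$,

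$$
\alpha\big(t,X+\tfrac r2,X-\tfrac r2\big)=-\Delta(t,X)\,s_a(r)+o(1),\qquad
s_a(r)=\begin{cases}\frac1{2\pi}\log\frac a{|r|},&d=2,\\[2pt] \frac1{4\pi}\big(\frac1{|r|}-\frac1a\big),&d=3.\end{cases}\tag{2}
$$

The scattering length satisfies $0<a<\infty$ if $d=2$, and $a^{-1}\in\mathbb R$ if $d=3$. The case $a^{-1}=0$ is the unitary gas.

These equations are widely used in numerical work, see e.g. [19]. To our knowledge, two basic questions about them have remained open. The first is whether the Cauchy problem can be solved, even for a short time. The second is whether they describe the limit of the mean-field dynamics with a short-range potential, once the direct and exchange terms are included.

There are three obstacles. Condition (2) gives no explicit evolution law for $\Delta$. The kinetic energy is infinite as soon as $\Delta\ne0$. Finally, dilations preserve the particle number, so the problem is critical in the class of states with finitely many particles.

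The closest result on the dynamics is due to Benedikter, Sok and Solovej [3], who prove global well-posedness for potentials with $V^2\le C(1-\nabla^2)$; see also [14, 15]. This excludes contact interactions and gives no control of the zero-range limit. Bräunlich, Hainzl and Seiringer [4, 5] justified the contact gap equation and the neglect of direct and exchange terms, proposed by Leggett [16], for translation-invariant equilibrium states. Schrödinger equations with a nonlinearity concentrated at fixed points are treated in [1, 8, 9]. Those works invert the same time kernels as we do, but the unknown strength of the singularity is a number at each point and not a field.

In this paper we answer both questions.

- For $d=2$, every state with $\operatorname{Tr}\gamma<\infty$ has a unique global evolution. For $d=3$ it has a unique local one (Theorem 5.3).
- Hartree–Fock–Bogoliubov solutions with bounded energy converge to these solutions as the range of the potential tends to zero, on every bounded time interval (Theorem 5.4).
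- In both dimensions, solutions with finite renormalized energy are global and conserve it (Theorem 5.5).

Our strategy comes from the work of Meda, Pinamonti and Siemssen [17] on semiclassical cosmology. They isolate a state-independent unbounded operator inside a renormalized expectation value, invert it by the Laplace transform, and obtain a contraction because the inverse is small on short intervals. Here, once the free motion of the centre of mass is removed, condition (2) takes the form

$$
\mathcal T\Delta=\mathcal R .\tag{3}
$$

The right side is the value on the diagonal of the free wave generated by the initial datum and the nonlinear terms. For $d=2$,

$$
4\pi\,\mathcal T\zeta(t)=\frac{d}{dt}\int_0^t\log(t-t')\,\zeta(t')\,dt'+\text{const}\cdot\zeta(t),
$$

which is the operator of [17] up to constants. Its inverse has norm $O(1/|\log T|)$ on an interval of length $T$ (Proposition 4.1). This factor multiplies the whole critical nonlinearity, so the existence time depends only on the conserved particle number.

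For $d=3$, $\mathcal T$ is a half derivative and no such factor appears. Global existence then follows from the energy, which we control by approximating the state without violating the Pauli principle (Proposition 3.2). In both dimensions the fixed point argument also needs a Strichartz estimate for the interacting pair in the coordinate of a single particle (Lemma 4.2). Mixed norms of this kind were used for bosonic pair functions in [13].

Section 2 fixes the setting, and Section 3 studies states of finite energy. Section 4 inverts $\mathcal T$ and integrates the linear equation for $\alpha$. The main theorems are proved in Section 5, and Section 6 lists remaining questions. The appendix contains two lemmas on regular potentials.

## 2 Paired Fermi gases with point interaction

### 2.1 Quasi-free states

Throughout, $d\in\{2,3\}$. Operators on $L^2(\mathbb R^d)$ are identified with their kernels, and a bar denotes conjugation of the kernel. Kernels are also regarded as functions of $X=(x+y)/2$ and $r=x-y$. We write $\|\cdot\|_2$ for the $L^2$ or Hilbert–Schmidt norm and $\|\cdot\|_{\rm op}$ for the operator norm.

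A *state* is a pair $(\gamma,\alpha)$ with $\gamma=\gamma^*$, $\alpha(x,y)=\alpha(y,x)$ and

$$
0\le\Gamma:=\begin{pmatrix}\gamma&\alpha\\ \bar\alpha&1-\bar\gamma\end{pmatrix}\le1,\qquad N:=\operatorname{Tr}\gamma<\infty .\tag{4}
$$

States *converge* if $\gamma$ converges in trace norm and $\alpha$ converges in $L^2$. The diagonal entries of the positive operator $\Theta=\Gamma-\Gamma^2$ are $\gamma-\gamma^2-\alpha\bar\alpha$ and its conjugate. Hence

$$
\eta:=\gamma-\alpha\bar\alpha\ge\gamma^2,\qquad N=\|\gamma\|_2^2+\|\alpha\|_2^2+\tfrac12\operatorname{Tr}\Theta .\tag{5}
$$

We shall use that positive operators converge in trace norm if they converge weakly and their traces converge to the trace of the limit [20].

### 2.2 The two-body Hamiltonian

We recall some facts from [2, Chapters I.1 and I.5]. Consider the functions $f\in L^2(\mathbb R^d)$ for which there is a number $Qf$ such that

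$$
L_af:=-\nabla^2f+(Qf)\,\delta\in L^2,\qquad f(r)=-(Qf)\,s_a(r)+o(1).
$$

On this domain $L_a$ is self-adjoint and bounded below. The Green function of $-\nabla^2-z$ satisfies $G_z(r)=s_a(r)+\tau(z)+o(1)$, where

$$
\tau(z)=-\frac1{4\pi}\log\frac{-z}{E}\quad(d=2),\qquad \tau(z)=\frac1{4\pi}\Big(\frac1a-\sqrt{-z}\Big)\quad(d=3).\tag{6}
$$

Here $E=4e^{-2\gamma_E}a^{-2}$ and $\gamma_E$ is Euler's constant. Consequently

$$
(L_a-z)^{-1}f=G_z*f-\frac{(G_z*f)(0)}{\tau(z)}G_z,\qquad Q(L_a-z)^{-1}f=\frac{(G_z*f)(0)}{\tau(z)} .\tag{7}
$$

In particular, $Q$ is bounded in the graph norm.

On the orthogonal complement of the radial functions, $L_a=-\nabla^2$. On radial functions $L_a$ has at most one eigenvector. Its remaining part is turned into multiplication by $\kappa^2$ by the unitary map

$$
L^2(\mathbb R_+)\ni g\mapsto c_d\int_0^\infty\kappa^{\frac{d-1}2}\big[\cos\vartheta_\kappa\,\mathsf j_0(\kappa|r|)-\sin\vartheta_\kappa\,\mathsf y_0(\kappa|r|)\big]g(\kappa)\,d\kappa .\tag{8}
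$$

The phase shift $\vartheta_\kappa$ is real, and $\mathsf j_n,\mathsf y_n$ are the ordinary ($d=2$) or spherical ($d=3$) Bessel functions.

We have $h_x+h_y=K-\nabla_r^2$ with $K=-\frac14\nabla_X^2$. The Hamiltonian of a pair is $H_a=K+L_a$.

### 2.3 The notion of solution

Put $p=8/d$, $q=4/(4-d)$ and

$$
Y=L^4_xL^2_y\cap L^4_yL^2_x,\qquad Y'=L^{4/3}_xL^2_y+L^{4/3}_yL^2_x .
$$

On a time interval $I$ we use the spaces

$$
S=L^p(I;Y),\qquad S'=L^{p'}(I;Y'),\qquad Z=L^q(I;L^2(\mathbb R^d)).
$$

Minkowski's inequality and a translation at fixed $r$ give

$$
\|A\|_Y\le C\|A\|_{L^2_rL^4_X},\qquad \|F\|_{L^2_rL^{4/3}_X}\le C\|F\|_{Y'} .\tag{9}
$$

Since $1/p'=1/q+1/p$, Hölder's inequality gives

$$
\|\Delta A\|_{S'}+\|A\Delta\|_{S'}\le C\|\Delta\|_Z\|A\|_S .\tag{10}
$$

The second equation in (1) has the form

$$
i\partial_t\alpha=(K-\nabla_r^2)\alpha+\Delta(t,X)\delta(r)+F,\qquad F\in S'.\tag{11}
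$$

For a test function $\varphi(t,X)$, a superscript $\varphi$ denotes integration against $\varphi\,dt\,dX$. If $\alpha\in L^\infty(I;L^2)$, then (9) and (11) imply

$$
-\nabla_r^2\alpha^\varphi+\Delta^\varphi\delta=\big((i\partial_t-K)\alpha-F\big)^\varphi\in L^2(\mathbb R^d).\tag{12}
$$

Thus the smeared condition $\alpha^\varphi=-\Delta^\varphi s_a+o(1)$ is equivalent to $\alpha^\varphi\in\operatorname{dom}L_a$. We always understand (2) in this sense.

**Definition 2.1.** A *solution* on a compact interval $I$ is a triple $(\gamma,\alpha,\Delta)\in S\times S\times Z$ with the following properties. The kernels $\gamma$ and $\alpha$ are respectively Hermitian and symmetric, and they are weakly continuous in $L^2$. In the interior of $I$, (1) holds in the sense of distributions and (2) holds for all $\varphi$. On a general interval we require this on every compact subinterval.

Complex conjugation combined with $t\mapsto-t$ maps solutions to solutions. It therefore suffices to argue forward in time.

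## 3 States of finite energy

**Definition 3.1.** Even potentials $V_\ell\le0$ in $C_c^\infty(\{|r|<\ell\})$, given for small $\ell>0$, form an *approximating family* if:

- $v_\ell:=\|V_\ell\|_{L^1}\to0$ as $\ell\to0$;
- $L_\ell:=-\nabla^2+V_\ell\to L_a$ in the strong resolvent sense;
- for some $\mu\ge1$ independent of $\ell$,

$$
L_\ell+\mu\ge1+v_\ell|V_\ell| .\tag{13}
$$

The usual rescaled potentials have these properties for every $a$ (Lemma A.1). We fix such a family and put $H_\ell=K+L_\ell$. Then $H_\ell\to H_a$ in the strong resolvent sense, and $H_a+\mu\ge1$. In the sense of quadratic forms, define

$$
\mathcal E_\ell(\Gamma)=2\operatorname{Tr}h\eta+\langle\alpha,H_\ell\alpha\rangle,\qquad
\mathcal E(\Gamma)=2\operatorname{Tr}h\eta+\langle\alpha,H_a\alpha\rangle .\tag{14}
$$

Both take values in $[-\mu N,\infty]$. The first equals $2\operatorname{Tr}h\gamma+\iint V_\ell|\alpha|^2$, written in a way that is familiar from the low-density limit [15]. We call the second the *renormalized energy*.

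A function in the form domain of $H_a$ need not lie in $H^1$. Its derivatives are nevertheless bounded operators. Set

$$
\|A\|_*=\|A\|_2+\|\nabla A\|_{\rm op}+\|A\nabla\|_{\rm op}.
$$

**Lemma 3.1.** *On the form domain of $H_a$ we have $\|\alpha\|_*^2\le C\langle\alpha,(H_a+\mu)\alpha\rangle$.*

*Proof.* Let $\psi(x,y)=\partial_jf(x)g(y)$ with Schwartz functions $f,g$. By the Cauchy–Schwarz inequality and the symmetry $x\leftrightarrow y$, it suffices to show that

$$
\langle\psi,(H_a+\mu)^{-1}\psi\rangle\le C\|f\|_2^2\|g\|_2^2 .
$$

At total momentum $P$ we use (7) with $z=-\mu-P^2/4$. The free resolvent contributes at most $2\|f\|_2^2\|g\|_2^2$. Since $|\tau(z)|^{-1}\le C|P|^{2-d}$, the other term is at most

$$
C\int|P|^{2-d}\Big(\int\frac{|\xi|\,|\hat f(\xi)\hat g(P-\xi)|}{|\xi|^2+|P|^2}d\xi\Big)^2dP
\le C\|g\|_2^2\int|\hat f(\xi)|^2\int\frac{|P|^{2-d}|\xi|^2}{(|\xi|^2+|P|^2)^2}\,dP\,d\xi .
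$$

The inner integral is finite and independent of $\xi$. ∎

**Proposition 3.2.**

*(i) If states $\Gamma_\ell$ converge to $\Gamma$, then $\mathcal E(\Gamma)\le\liminf\mathcal E_\ell(\Gamma_\ell)$. The functional $\mathcal E$ is itself lower semicontinuous.*

*(ii) If $\mathcal E(\Gamma)<\infty$, there are states $\Gamma_\ell\to\Gamma$ with $\mathcal E_\ell(\Gamma_\ell)\to\mathcal E(\Gamma)$.*

*Proof.* (i) We have $\eta_\ell\to\eta$ in trace norm, so $\operatorname{Tr}\min(h,n)\eta_\ell$ converges for each $n$. By strong resolvent convergence,

$$
\langle\alpha_\ell,\min(H_\ell,n)\alpha_\ell\rangle\to\langle\alpha,\min(H_a,n)\alpha\rangle .
$$

Now let $n\to\infty$. The second claim follows in the same way.

(ii) We first ignore the constraint (4) and construct symmetric kernels $\beta_\ell$ with

$$
\|\beta_\ell\|_*\to0,\qquad \langle\alpha+\beta_\ell,H_\ell(\alpha+\beta_\ell)\rangle\to\langle\alpha,H_a\alpha\rangle .\tag{15}
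$$

Finite sums of products $\phi(X)f(r)$, with $\phi$ Schwartz and $f\in\operatorname{dom}L_a$ even, are dense among the symmetric elements of the form domain. By Lemma 3.1 and a diagonal argument, it suffices to prove (15) for such sums.

Replace each $f$ by $f_\ell=(L_\ell+\mu)^{-1}(L_a+\mu)f$. Then $f_\ell\to f$ in $L^2$ and $(L_\ell+\mu)f_\ell=(L_a+\mu)f$, which gives the second limit in (15). Moreover,

$$
(-\nabla^2+\mu)(f_\ell-f)=(Qf)\delta-V_\ell f_\ell=:\nu_\ell .
$$

The measures $\nu_\ell$ are supported in $\{|r|\le\ell\}$ and tend to zero as distributions. Their total variation is bounded, because (13) gives

$$
\|V_\ell f_\ell\|_{L^1}^2\le v_\ell\int|V_\ell||f_\ell|^2\le\langle f_\ell,(L_\ell+\mu)f_\ell\rangle .
$$

So $\hat\nu_\ell$ is uniformly bounded and tends to zero locally uniformly. Hence $\sup_k(1+|k|)|\hat f_\ell(k)-\hat f(k)|\to0$. In momentum space, the operator with kernel $\phi(X)(f_\ell-f)(r)$ has a kernel proportional to $\hat\phi(\xi-\xi')(\hat f_\ell-\hat f)(\frac{\xi+\xi'}2)$. Schur's test now gives the first limit in (15).

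To restore (4) we use a Bogoliubov rotation. Write $\beta=\beta_\ell$, with $\ell$ small, and set

$$
u=(1-\beta\bar\beta)^{1/2}=1-\beta(1+\bar u)^{-1}\bar\beta,\qquad
\mathcal V=\begin{pmatrix}u&\beta\\-\bar\beta&\bar u\end{pmatrix}.
$$

Since $u\beta=\beta\bar u$, the operator $\mathcal V$ is unitary. Then $\Gamma_\ell=\mathcal V\Gamma\mathcal V^*$ is the state with

$$
\begin{aligned}
\gamma_\ell&=u\gamma u+\beta\bar\alpha u+u\alpha\bar\beta+\beta(1-\bar\gamma)\bar\beta,\\
\alpha_\ell&=u\alpha\bar u+\beta(1-\bar\gamma)\bar u-u\gamma\beta-\beta\bar\alpha\beta .
\end{aligned}
$$

Insert the second expression for $u$. The differences $\gamma_\ell-\gamma$ and $\alpha_\ell-\alpha-\beta$ become finite sums of products $A_1BA_2$ with $B$ uniformly bounded. Each $A_i$ is one of $\gamma,\alpha,\beta$ or their conjugates, and at least one of the two is $\beta$ or $\bar\beta$.

The trace norm and the $H^1(\mathbb R^{2d})$ norm of such a product are at most $C\|A_1\|_*\|A_2\|_*$. We have $\|\alpha\|_*<\infty$ by Lemma 3.1, and $\gamma\in H^1$ by (5). Hence both differences tend to zero in both norms.

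Since $V_\ell\le0$, the $H^1$ norm controls the form norm of $H_\ell+\mu$ uniformly in $\ell$. Together with (15), this gives $\langle\alpha_\ell,H_\ell\alpha_\ell\rangle\to\langle\alpha,H_a\alpha\rangle$. Finally, $\Theta_\ell=\mathcal V\Theta\mathcal V^*$ and $\|\nabla(\mathcal V-1)\|_{\rm op}\to0$, so

$$
2\operatorname{Tr}h\eta_\ell=\|\nabla\gamma_\ell\|_2^2+\tfrac12\|\nabla\mathcal V\Theta^{1/2}\|_2^2\to\|\nabla\gamma\|_2^2+\tfrac12\|\nabla\Theta^{1/2}\|_2^2=2\operatorname{Tr}h\eta .\qquad∎
$$

**Remark 3.1.** By (i), $\mathcal E(\Gamma)\le2\operatorname{Tr}h\gamma$. There are also many finite-energy states with a singular pair function. Take any symmetric $\alpha$ in the form domain with $\|\alpha\|_{\rm op}\le\frac12$, and put $\gamma=\frac12(1-\sqrt{1-4\alpha\bar\alpha})$. Then $\Gamma$ is a projection and $\eta=\gamma^2\le4(\alpha\bar\alpha)^2$. By Lemma 3.1, $\mathcal E(\Gamma)<\infty$.

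## 4 Integration of the equation for the pair wave function

### 4.1 The operator $\mathcal T$ and its inverse

Let $\mathcal T$ be the retarded convolution whose Laplace symbol is $\tau(i\lambda)$. By (6),

$$
4\pi\mathcal T\zeta=
\begin{cases}
\dfrac d{dt}\displaystyle\int_0^t\log(t-t')\,\zeta(t')\,dt'+\big(\gamma_E+\log E+\tfrac{i\pi}2\big)\zeta,&d=2,\\[8pt]
-e^{-i\pi/4}\dfrac d{dt}\displaystyle\int_0^t\frac{\zeta(t')}{\sqrt{\pi(t-t')}}\,dt'+\dfrac\zeta a,&d=3 .
\end{cases}
$$

We consider finite times $T\le T_0$, with the following conventions:

$$
\begin{aligned}
d=2:&\qquad T_0=(eE)^{-1},&&\varepsilon(T)=1/\log\tfrac1{ET};\\
d=3:&\qquad T_0=a^2/4\in(0,\infty],&&\varepsilon(T)=1 .
\end{aligned}
$$

In this section and in Section 5.1, the constants $C$ and $C_0$ depend only on $d$.

**Proposition 4.1.** *Let $f\in C_c^\infty(\mathbb R^d\setminus\{0\})$, and put $\zeta(t)=Qe^{-itL_a}f$ and $R(t)=(e^{it\nabla^2}f)(0)$ for $t\ge0$. Then $\mathcal T\zeta=R$, and*

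$$
\|\zeta\|_{L^q(0,T)}\le C\varepsilon(T)\|f\|_2 .\tag{16}
$$

*Proof.* Both functions are bounded and continuous. Write $\tilde\zeta(z)=\int_0^\infty e^{izt}\zeta(t)\,dt$ for $\operatorname{Im}z>0$. By (7),

$$
\tau(z)\tilde\zeta(z)=-i(G_z*f)(0)=\tilde R(z),
$$

which is the equation $\mathcal T\zeta=R$.

Put $\sigma=(d-2)/2$. Polar coordinates in momentum space give

$$
\tilde R(z)=-i\int_0^\infty\frac{g(\omega)}{\omega-z}\,d\omega,\qquad g(\omega)=\frac{\omega^\sigma}{2(2\pi)^{d/2}}\int_{\mathbb S^{d-1}}\hat f(\sqrt\omega\,\theta)\,d\theta ,
$$

and $\int|g|^2\omega^{-\sigma}d\omega\le C\|f\|_2^2$. The weight $|\omega|^{-\sigma}$ belongs to the Muckenhoupt class $A_2$. The Hilbert transform and the Poisson integrals are therefore uniformly bounded on $L^2(|\omega|^{-\sigma}d\omega)$ [21, Chapter V]. On the line $z=\omega+i/T$ we obtain

$$
\int_{\mathbb R}|z|^{-\sigma}|\tilde R(z)|^2d\omega\le C\|f\|_2^2 .
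$$

On this line $|z|\ge1/T$, so (6) gives $|\tau(z)|\ge|z|^\sigma/(8\pi\varepsilon(T))$. Dividing by $\tau$, we find

$$
\int_{\mathbb R}|z|^{\sigma}|\tilde\zeta(z)|^2d\omega\le C\varepsilon(T)^2\|f\|_2^2 .
$$

This bounds $1_{t>0}\,e^{-t/T}\zeta$ in $\dot H^{\sigma/2}(\mathbb R)$, which embeds in $L^q(\mathbb R)$. ∎

### 4.2 Dispersion of an interacting pair

We use the Strichartz estimate $\|e^{it\nabla^2}f\|_{L^p(\mathbb R;L^4)}\le C\|f\|_2$, see [22].

**Lemma 4.2.** *If $H$ is one of $h_x-h_y$, $h_x+h_y$ and $H_a$, then $\|e^{-itH}A\|_{L^p(\mathbb R;Y)}\le C\|A\|_2$.*

*Proof.* For $H=h_x\pm h_y$, the evolution in $y$ does not change the norm in $L^4_xL^2_y$. The bound follows from Minkowski's inequality and the Strichartz estimate in $x$. The same argument applies with $x$ and $y$ exchanged.

For $H_a$ we decompose $A$ in the variable $r$ as in Section 2.2. The non-radial part evolves freely. Since $p\ge2$, (9) shows that the norm in $L^2_rL^p_tL^4_X$ dominates the norm in $L^p_tY$. The bound state part is therefore controlled by the Strichartz estimate for $K$.

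The remaining part is given by (8), with $g(\kappa)$ replaced by $e^{-it(\kappa^2+K)}g(\kappa)$ and $g\in L^2(\mathbb R_+;L^2_X)$. Write $\mathsf y_0=\mathsf j_1+b$. This produces three terms.

The term with $\mathsf j_0$ is a free wave. The term with $\mathsf j_1$ keeps its modulus when multiplied by the unit vector $r/|r|$. After this multiplication it is a vector of free waves of angular momentum one. By unitarity of the Hankel transforms, both waves have $L^2$ norm at most $C\|g\|$, so the free estimate applies.

For the third term we use

$$
\rho^{\frac{d-1}2}|b(\rho)|\le C\min(1,\rho^{-1}).
$$

For $d=3$ this holds because $b(\rho)=-\rho^{-2}\sin\rho$. For $d=2$, $b$ is logarithmic at zero, and $\mathsf y_0$ and $\mathsf j_1$ both equal $\sqrt{2/(\pi\rho)}\sin(\rho-\pi/4)+O(\rho^{-3/2})$ at infinity.

At fixed $r$, the Strichartz estimate for $K$ thus bounds the $L^p_tL^4_X$ norm of the third term by

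$$
C|r|^{-\frac{d-1}2}\int_0^\infty\min\Big(1,\frac1{\kappa|r|}\Big)\|g(\kappa)\|_{L^2_X}\,d\kappa .
$$

The kernel $\min(1,(\kappa\rho)^{-1})$ is bounded on $L^2(\mathbb R_+)$, by Schur's test with the function $\kappa^{-1/2}$. So the third term has norm at most $C\|g\|$ in $L^2_rL^p_tL^4_X$. ∎

We also need the Christ–Kiselev lemma [11]. It states that if $F\mapsto\int_Ik(t,t')F(t')\,dt'$ is bounded between vector-valued spaces $L^{r_1}(I)$ and $L^{r_2}(I)$ with $r_1<r_2$, then restricting the integral to $t'<t$ increases the bound by at most a factor $C(r_1,r_2)$.

**Proposition 4.3.** *Let $I=[0,T]$ with $T\le T_0$, and let $\alpha_0\in L^2$ and $F\in S'$. There is exactly one pair $(\alpha,\Delta)$ solving (11) and (2) with $\alpha(0)=\alpha_0$, such that $\alpha$ is weakly continuous in $L^2$ and $\Delta\in Z$. The function $\alpha$ is strongly continuous and is given by Duhamel's formula for $H_a$. Moreover,*

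$$
\|\alpha\|_{L^\infty L^2}+\|\alpha\|_S+\varepsilon(T)^{-1}\|\Delta\|_Z\le C\big(\|\alpha_0\|_2+\|F\|_{S'}\big),\tag{17}
$$

$$
\|\alpha(t)\|_2^2=\|\alpha_0\|_2^2+2\operatorname{Im}\int_0^t\langle\alpha,F\rangle\,dt' .\tag{18}
$$

*The corresponding statements, without $\Delta$, hold for $i\partial_t\gamma=[h,\gamma]+F$.*

*Proof.* The algebraic tensor product $\mathcal D=C_c^\infty(\mathbb R^d_X)\otimes C_c^\infty(\mathbb R^d_r\setminus\{0\})$ is dense in $L^2$ and in $Y'$. Suppose first that $\alpha_0\in\mathcal D$ and that $F$ is a step function with values in $\mathcal D$. Then

$$
\alpha(t)=e^{-itH_a}\alpha_0-i\int_0^te^{-i(t-t')H_a}F(t')\,dt',\qquad \Delta=Q\alpha
$$

satisfy (11), (2) and (18).

Write $A\in\mathcal D$ as $\sum\phi_j(X)f_j(r)$ with orthonormal $\phi_j$. Then $\|Qe^{-itH_a}A\|_{L^2_X}^2=\sum|Qe^{-itL_a}f_j|^2$. Since $q\ge2$, (16) gives

$$
\|Qe^{-itH_a}A\|_Z\le C\varepsilon(T)\|A\|_2 .
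$$

The proof of (16) uses only (7), so this bound extends to all $A\in L^2_X(\operatorname{dom}L_a)$. The dual form of Lemma 4.2 is

$$
\Big\|\int e^{it'H_a}F(t')\,dt'\Big\|_2\le C\|F\|_{S'} .
$$

These two bounds and Lemma 4.2 prove (17) if the Duhamel integral is taken over all of $I$. Since $p'<\min(p,q)$, the Christ–Kiselev lemma gives the bounds in $S$ and $Z$ for the retarded integral. The bound in $L^\infty L^2$ is immediate.

General data are reached by density. Condition (2) survives the limit, because $L_a\alpha^\varphi$ converges by (12) and $L_a$ is closed.

For uniqueness, let $\alpha_0=0$ and $F=0$. By (12), $\alpha$ solves $i\partial_t\alpha=H_a\alpha$ weakly when tested against $C_c^\infty\otimes\operatorname{dom}L_a$. This space is a core for $H_a$. Hence $\alpha=0$, and then $\Delta=0$ by (11). The equation for $\gamma$ is treated in the same way with $h_x-h_y$. ∎

## 5 The Bogoliubov–de Gennes equations as a fixed point equation

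### 5.1 Local solutions, and global solutions in two dimensions

For $w=(\gamma,\alpha,\Delta)$, with $\gamma$ Hermitian and $\alpha$ symmetric, put

$$
\|w\|=\|\gamma\|_S+\|\alpha\|_S+\varepsilon(T)^{-1}\|\Delta\|_Z .
$$

Let $w_0$ be the solution of the two linear problems of Proposition 4.3 with data $(\gamma_0,\alpha_0)$ and no sources. Let $\mathcal B(w_1,w_2)$ be their solution with zero data and with the sources

$$
\Delta_1\bar\alpha_2-\alpha_2\bar\Delta_1\quad\text{for }\gamma,\qquad -\gamma_2\Delta_1-\Delta_1\bar\gamma_2\quad\text{for }\alpha .
$$

Both $w_0$ and $\mathcal B$ respect the symmetries of the kernels. By Proposition 4.3, $w$ is a solution with the given data if and only if

$$
w=w_0+\mathcal B(w,w).\tag{19}
$$

The same proposition shows that solutions are strongly continuous in $L^2$, and that solutions on adjacent intervals with matching data can be joined. By (10), (17) and (5),

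$$
\|\mathcal B(w_1,w_2)\|\le C_0\,\varepsilon(T)\|w_1\|\|w_2\|,\qquad \|w_0\|\le C\sqrt N .\tag{20}
$$

**Proposition 5.1.** *Every state is the initial value of a solution on some interval $[0,T]$. Two solutions with the same initial value agree on their common interval. For $d=2$ one can take*

$$
T=E^{-1}\exp(-1-C\sqrt N).\tag{21}
$$

*Proof.* Suppose that $8C_0\varepsilon(T)\|w_0\|\le1$. By (20), the right side of (19) maps the ball of radius $2\|w_0\|$ into itself, with Lipschitz constant at most $\frac12$. It therefore has a fixed point.

For $d=2$ the condition follows from (21). For $d=3$ it holds for small $T$, because $p,q<\infty$ and so $\|w_0\|\to0$ as $T\to0$.

For uniqueness we omit the factor $\varepsilon(T)^{-1}$ from the norm. Since $\varepsilon(T)\le1$, two solutions satisfy

$$
\|w-\tilde w\|\le C(\|w\|+\|\tilde w\|)\|w-\tilde w\| .
$$

The sum of the two norms tends to zero with $T$. So the solutions agree for a short time, and by continuity they agree throughout. ∎

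**Proposition 5.2.** *If a solution starts from a state, then $\Gamma(t)$ is a state, unitarily equivalent to $\Gamma(0)$. The quantities $N$ and $\|\gamma\|_2^2+\|\alpha\|_2^2$ are constant.*

*Proof.* Equations (1) are equivalent to $i\partial_t\Gamma=[\mathbb H+W,\Gamma]$ in the sense of forms on $H^2\oplus H^2$, where

$$
\mathbb H=\begin{pmatrix}h&0\\0&-h\end{pmatrix},\qquad W=\begin{pmatrix}0&\Delta\\ \bar\Delta&0\end{pmatrix}.
$$

We have $\|W\psi\|_{L^{p'}L^{4/3}}\le\|\Delta\|_Z\|\psi\|_{L^pL^4}$. Applying the Strichartz estimates on subintervals where $\|\Delta\|_Z$ is small, as in [22], we solve $i\partial_t\psi=(\mathbb H+W)\psi$ in $C_tL^2\cap L^p_tL^4$ from any initial time. Since $W$ is Hermitian, the propagator $\mathcal U(t)$ is unitary.

Let $\psi_1,\psi_2$ be two such solutions and let $J_n$ be spatial mollifiers. The functions $J_n\psi_j$ are absolutely continuous in $H^2$, and

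$$
i\frac d{dt}\langle J_n\psi_1,\Gamma J_n\psi_2\rangle=\langle[W,J_n]\psi_1,\Gamma J_n\psi_2\rangle-\langle\Gamma J_n\psi_1,[W,J_n]\psi_2\rangle .
$$

The terms $[W,J_n]\psi_j$ tend to zero in $L^{p'}L^{4/3}$. The functions $\Gamma J_n\psi_j$ are bounded in $L^pL^4$, since $\|Af\|_{L^4}\le\|A\|_Y\|f\|_2$. Hence $\Gamma(t)=\mathcal U(t)\Gamma(0)\mathcal U(t)^*$. In particular, $0\le\Gamma(t)\le1$ and $\operatorname{Tr}\Theta$ is constant.

Put $\mathcal I=\iint\bar\alpha(x,y)\gamma(x,y)\Delta(y)\,dx\,dy$. The symmetries of the kernels give

$$
\langle\gamma,\Delta\bar\alpha-\alpha\bar\Delta\rangle=\mathcal I-\bar{\mathcal I},\qquad \langle\alpha,-\gamma\Delta-\Delta\bar\gamma\rangle=-2\mathcal I .
$$

The imaginary parts cancel, so $\|\gamma\|_2^2+\|\alpha\|_2^2$ is constant by (18). By (5), $N$ is finite and constant. ∎

**Theorem 5.3.** *Let $d\in\{2,3\}$, let the scattering length be arbitrary, and let $\Gamma_0$ be any state. Then (1), (2) have a unique maximal solution with $\Gamma(0)=\Gamma_0$. It is a continuous curve of states with constant particle number. On compact time intervals it depends continuously on $\Gamma_0$. For $d=2$ it exists for all $t\in\mathbb R$.*

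*Proof.* Existence, uniqueness and conservation follow from Propositions 5.1 and 5.2. For $d=2$ the time step (21) depends only on the conserved number $N$, so it can be repeated indefinitely.

The contraction argument and (17) give Lipschitz dependence in $L^2$ on each step. A compact piece of a trajectory is compact in $L^2$. By (17), a single step size therefore works for all data close to it. This proves continuous dependence in $L^2$.

Continuity in trace norm, both in $t$ and in $\Gamma_0$, then follows from positivity and the conservation of $N$. ∎

### 5.2 The zero-range limit, and global solutions in three dimensions

For the potential $V_\ell$, the Hartree–Fock–Bogoliubov equations for spin-singlet states are

$$
\begin{aligned}
i\partial_t\gamma&=[h+M,\gamma]+\Pi\bar\alpha-\alpha\bar\Pi,\\
i\partial_t\alpha&=(h+M)\alpha+\alpha(h+\bar M)+\Pi-\gamma\Pi-\Pi\bar\gamma .
\end{aligned}\tag{22}
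$$

Here $\Pi$ has the kernel $V_\ell(x-y)\alpha(x,y)$. With $\varrho(x)=\gamma(x,x)$, the operator $M$ is multiplication by $2V_\ell*\varrho$ minus the operator with kernel $V_\ell(x-y)\gamma(x,y)$.

By Lemma A.2, states with $\mathcal E_\ell<\infty$ have global solutions. These conserve $N$, $\|\gamma\|_2^2+\|\alpha\|_2^2$ and $\mathcal E_\ell+\mathcal W_\ell$, where

$$
\mathcal W_\ell=\iint V_\ell(x-y)\big(2\varrho(x)\varrho(y)-|\gamma(x,y)|^2\big)\,dx\,dy .
$$

**Theorem 5.4.** *Let $V_\ell$ be an approximating family and let $\Gamma_\ell(t)$ solve (22). Assume that the states $\Gamma_\ell(0)$ converge to $\Gamma_0$ and that $\sup_\ell\mathcal E_\ell(\Gamma_\ell(0))<\infty$.*

*Then the solution $\Gamma(t)$ of (1), (2) with initial value $\Gamma_0$ is global, and $\Gamma_\ell(t)\to\Gamma(t)$ uniformly on bounded time intervals. Moreover, $\Delta\in L^\infty(\mathbb R;L^2)$ and*

$$
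\mathcal E(\Gamma(t))\le\liminf_{\ell\to0}\mathcal E_\ell(\Gamma_\ell(0)).
$$

*Proof.* **Uniform bounds.** Put $e_\ell=\mathcal E_\ell+\mu N$, and omit the index $\ell$ on the state for the moment. By (13) and (14),

$$
e_\ell\ge\operatorname{Tr}(1-\nabla^2)\eta+\|\alpha\|_2^2+\tfrac14\|\nabla_X\alpha\|_2^2+v_\ell\iint|V_\ell||\alpha|^2 .\tag{23}
$$

We have $\varrho(x)=\|\eta^{1/2}(x,\cdot)\|_2^2+\|\alpha(x,x-\cdot)\|_2^2$. By (23), these two $L^2$-valued functions of $x$ have squared $H^1$ norm at most $Ce_\ell$. The embedding $H^1\subset L^4$ and (5) give

$$
\|\varrho\|_2+\|\gamma\|_Y^2+\|\alpha\|_Y^2+\|\nabla\gamma\|_2^2\le Ce_\ell .\tag{24}
$$

Since $|\gamma(x,y)|^2\le\varrho(x)\varrho(y)$, it follows that $|\mathcal W_\ell|\le Cv_\ell e_\ell^2$. Conservation of energy then yields

$$
|e_\ell(t)-e_\ell(0)|\le Cv_\ell\big(e_\ell(t)^2+e_\ell(0)^2\big).
$$

The function $e_\ell(t)$ is continuous and $v_\ell\to0$. For small $\ell$ we conclude that

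$$
\sup_t|e_\ell(t)-e_\ell(0)|\le Cv_\ell .\tag{25}
$$

For a kernel $B$ put $[B]=\|B\|_{L^1_rL^2_X}$. For a multiplication operator let $[B]$ be the $L^2$ norm of the function, and for a sum of the two types add the norms. Hölder's and Minkowski's inequalities give

$$
\|BA\|_{Y'}+\|AB\|_{Y'}\le C[B]\|A\|_Y,\qquad \|Bg\|_2\le[B]\|g\|_\infty .\tag{26}
$$

By the Cauchy–Schwarz inequality, (23) and (24),

$$
[\Pi_\ell]^2\le e_\ell,\qquad [M_\ell]\le3v_\ell\|\varrho_\ell\|_2\le Cv_\ell .\tag{27}
$$

So $\Delta_\ell(x):=\int\Pi_\ell(x,y)\,dy$ is bounded in $L^\infty_tL^2$. Since $\Pi_\ell$ is supported in $|x-y|\le\ell$, for $g\in C_c^\infty$ we have

$$
\|\Pi_\ell g-\Delta_\ell g\|_2\le C\ell\|\nabla g\|_\infty .\tag{28}
$$

**The limiting equations.** By (22) and (24)–(27), $\gamma_\ell$ and $\alpha_\ell$ are equicontinuous in time for the weak topology of $L^2$. Along a subsequence they converge weakly, locally uniformly in $t$, to weakly continuous kernels $\gamma,\alpha\in L^\infty_tY$. We may also assume that $\Delta_\ell\to\Delta$ weak-$*$ in $L^\infty_tL^2$.

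Let $P_R$ project onto frequencies larger than $R$. Then $\|P_R\gamma_\ell\|_{\rm op}\le C/R$ by (24). Since $\alpha_\ell\bar\alpha_\ell\le\gamma_\ell$, also

$$
\|P_R\alpha_\ell\|_{\rm op}^2\le\|P_R\gamma_\ell P_R\|_{\rm op}\le C/R .
$$

For each $f\in L^2$ and each $t$, the functions $\gamma_\ell(t)f$ and $\alpha_\ell(t)f$ therefore converge strongly in $L^2_{\rm loc}$.

Now take matrix elements of (22) between functions in $C_c^\infty$. The terms containing $M_\ell$ vanish in the limit by (26) and (27). By (28), $\Pi_\ell$ can be replaced by $\Delta_\ell$. Each remaining nonlinear term pairs a weakly convergent, compactly supported factor with a locally strongly convergent one. Hence the limit satisfies (1).

**The boundary condition.** Smearing the second equation in (22) gives

$$
L_\ell\alpha_\ell^\varphi=\big((i\partial_t-K)\alpha_\ell-F_\ell\big)^\varphi ,
$$

where $F_\ell$ collects the nonlinear terms and is bounded in $L^\infty_tY'$. By (9), the functions $g_\ell=(L_\ell+\mu)\alpha_\ell^\varphi$ are bounded in $L^2$. Let $g$ be a weak limit point. Strong resolvent convergence gives $\alpha^\varphi=(L_a+\mu)^{-1}g$, so $\alpha^\varphi\in\operatorname{dom}L_a$. This is (2).

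The limit is thus a global solution. By uniqueness it is the solution of Theorem 5.3, and the whole family converges.

**Strong convergence.** Let $t_\ell\to t$. The pairs $(\gamma_\ell,\alpha_\ell)(t_\ell)$ converge weakly to $(\gamma,\alpha)(t)$. Both evolutions conserve $\|\gamma\|_2^2+\|\alpha\|_2^2$ and $N$, and these quantities converge at time zero. So the convergence is strong in $L^2$, and it holds in trace norm for $\gamma_\ell$. This proves uniform convergence on bounded intervals.

The energy inequality follows from (25) and Proposition 3.2(i). ∎

**Theorem 5.5.** *Let $d\in\{2,3\}$ and let the scattering length be arbitrary. If $\mathcal E(\Gamma_0)<\infty$, the solution of (1), (2) with initial value $\Gamma_0$ is global. It satisfies $\Delta\in L^\infty(\mathbb R;L^2)$ and $\mathcal E(\Gamma(t))=\mathcal E(\Gamma_0)$ for all $t$.*

*Proof.* Apply Theorem 5.4 to the states given by Proposition 3.2(ii). This yields global existence, the bound on $\Delta$, and $\mathcal E(\Gamma(t))\le\mathcal E(\Gamma_0)$. Now start from $\Gamma(t)$ and solve backwards. By uniqueness we return to $\Gamma_0$, which gives the opposite inequality. ∎

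**Remark 5.1.** The initial state in Theorem 5.4 need not be adapted to the potential. Since $\mathcal E_\ell\le2\operatorname{Tr}h\gamma$, any fixed state with finite kinetic energy is allowed.

The unitary gas has an additional scaling symmetry [10]. Combined with Theorem 5.5, it determines the behaviour of an expanding cloud at large times.

**Corollary 5.6.** *Let $d=3$ and $a^{-1}=0$. Assume that $\mathcal E(\Gamma_0)<\infty$ and $\operatorname{Tr}|x|^2\gamma_0<\infty$. Then $\|\Delta(t)\|_2\le C(1+t)^{-1/2}$ for almost all $t>0$. Moreover, $e^{ith}\gamma(t)e^{-ith}$ and $e^{itH_a}\alpha(t)$ converge in $L^2$ as $t\to\infty$.*

*Proof.* For a real function $\phi$ let $\Gamma^\phi$ be the state $(e^{i\phi}\gamma e^{-i\phi},e^{i\phi}\alpha e^{i\phi})$. If $\phi$ is Lipschitz, then

$$
\mathcal E_\ell(\Gamma^\phi)+\mathcal E_\ell(\Gamma^{-\phi})=2\mathcal E_\ell(\Gamma)+2\operatorname{Tr}|\nabla\phi|^2\gamma .
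$$

By Proposition 3.2, the same relation holds for $\mathcal E$ with "$\le$". Take $\phi=\min(|x|^2/2,n)$ and let $n\to\infty$. Lower semicontinuity shows that $\Gamma_0^{-|x|^2/2}$ has finite energy. Let $(\gamma',\alpha',\Delta')$ be its solution on $[0,1]$.

Put $t'=t/(1+t)$ and

$$
\mathcal L_tf(x)=(1+t)^{-3/2}e^{i|x|^2/(2+2t)}f\big(x/(1+t)\big).
$$

This unitary map satisfies $(i\partial_t-h)\mathcal L_t=(1+t)^{-2}\mathcal L_t(i\partial_{t'}-h)$. Hence

$$
\gamma=\mathcal L_t\gamma'(t')\mathcal L_t^*,\qquad \alpha=\mathcal L_t\alpha'(t')\mathcal L_t^{\mathsf T},\qquad \Delta=\frac{e^{i|x|^2/(1+t)}}{(1+t)^2}\,\Delta'\Big(t',\frac x{1+t}\Big)
$$

solve (1) with initial value $\Gamma_0$. They also satisfy (2), because $s_a=1/(4\pi|r|)$ is homogeneous and $|x|^2+|y|^2=2|X|^2+|r|^2/2$.

Now $\|\Delta(t)\|_2=(1+t)^{-1/2}\|\Delta'(t')\|_2$, which gives the decay. The transformation preserves the norms in $S$ and $Z$, so these are finite on $[0,\infty)$. By (10) and the dual form of Lemma 4.2, the Duhamel integrals converge in $L^2$. ∎

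## 6 Conclusion

The zero-range BdG equations define a global dynamics on all states with finite particle number in two dimensions, and on all finite-energy states in three. On finite-energy states this dynamics is the limit of the full Hartree–Fock–Bogoliubov dynamics, and the limit depends on the potential only through its scattering length.

Several questions remain. We have not proved global existence in three dimensions for states of infinite energy, which is a large-data critical problem without a logarithmic gain. Theorem 5.4 relies on compactness and gives no rate of convergence. We have also not treated external traps, gases of positive density, or the derivation from the many-body Schrödinger equation.

## A Short-range potentials

The convergence in the next lemma is classical [2]. We include the argument because we also need (13).

**Lemma A.1.** *Let $\chi\ge0$ be smooth, radial and supported in $\{|r|<1\}$, with $\|\chi\|_2=1$. For every scattering length there are $g_\ell>0$ such that $V_\ell=-g_\ell\ell^{-2}\chi(\cdot/\ell)^2$ is an approximating family.*

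*Proof.* Let $B(k)=\chi(-\nabla^2+k^2)^{-1}\chi$, and let $m(k)$ be its largest eigenvalue. We expand its kernel as $k\to0$.

For $d=3$,

$$
B(k)=B(0)-\frac k{4\pi}|\chi\rangle\langle\chi|+O(k^2).
$$

By the Perron–Frobenius theorem, $m(0)$ is simple, and its normalized eigenvector $\phi$ satisfies $c:=|\langle\chi,\phi\rangle|^2>0$. Thus $m(k)=m(0)-ck/(4\pi)+O(k^2)$. We choose $g_\ell^{-1}=m(0)-c\ell/(4\pi a)$.

For $d=2$,

$$
B(k)=-\frac{\log k}{2\pi}|\chi\rangle\langle\chi|+B_0+o(1)
$$

with $B_0$ bounded. The top eigenvector tends to $\phi=\chi$, and the rest of the spectrum stays bounded. Moreover, $m(k)=-\frac1{2\pi}\log k+\langle\chi,B_0\chi\rangle+o(1)$. We put $c=1$ and choose $g_\ell^{-1}=-\frac1{2\pi}\log(\ell\sqrt E)+\langle\chi,B_0\chi\rangle$.

In both cases $v_\ell=g_\ell\ell^{d-2}\to0$. For fixed large $\kappa$,

$$
g_\ell^{-1}-m(\ell\kappa)=\ell^{d-2}\big(-c\,\tau(-\kappa^2)+o(1)\big),\qquad
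\ell^{d-2}\big(g_\ell^{-1}-B(\ell\kappa)\big)^{-1}\to-\frac{|\phi\rangle\langle\phi|}{c\,\tau(-\kappa^2)} .
$$

Choose $\kappa$ with $-c\,\tau(-\kappa^2)>1$. For small $\ell$,

$$
\big((1+v_\ell)g_\ell\big)^{-1}\ge g_\ell^{-1}-\ell^{d-2}>m(\ell\kappa).
$$

The Birman–Schwinger principle gives $-\nabla^2+(1+v_\ell)V_\ell\ge-\kappa^2$. This is (13) with $\mu=1+\kappa^2$.

For $f\in L^2$ put $\psi=G_{-\kappa^2}*f$ and $\psi_\ell=\chi\,\psi(\ell\,\cdot)$. Then $\psi_\ell\to\psi(0)\chi$ in $L^2$. The resolvent identity and rescaling give

$$
\langle f,(L_\ell+\kappa^2)^{-1}f\rangle=\langle f,\psi\rangle+\ell^{d-2}\big\langle\psi_\ell,(g_\ell^{-1}-B(\ell\kappa))^{-1}\psi_\ell\big\rangle\to\langle f,\psi\rangle-\frac{|\psi(0)|^2}{\tau(-\kappa^2)} .
$$

By (7), the limit is $\langle f,(L_a+\kappa^2)^{-1}f\rangle$, for all large $\kappa$. Vitali's theorem extends this weak convergence to non-real spectral parameters, where it implies strong convergence. ∎

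The following is the elementary case of the theory in [3], in the form that we use.

**Lemma A.2.** *Fix $\ell$. For every state with $\operatorname{Tr}h\gamma<\infty$, (22) has a unique global solution that is continuous in the space $\mathcal X_1$ defined below. It consists of states and conserves $N$, $\|\gamma\|_2^2+\|\alpha\|_2^2$ and $\mathcal E_\ell+\mathcal W_\ell$.*

*Proof.* Let $\Lambda=(1-\nabla^2)^{1/2}$. For $n=1,2$ let $\mathcal X_n$ have the norm $\|\Lambda^n\gamma\Lambda^n\|_{\rm tr}+\|\alpha\|_{H^n}$. Multiplication by $V_\ell(x-y)$ is bounded on $H^n(\mathbb R^{2d})$, and

$$
\|V_\ell*\varrho\|_{C^n}\le C\|\gamma\|_{\rm tr},\qquad \|\Lambda^nAB\Lambda^n\|_{\rm tr}\le\|A\|_{H^n}\|B\|_{H^n}.
$$

The interaction terms are therefore locally Lipschitz on $\mathcal X_n$, and local solutions exist and are unique.

Since $M$ and $\Pi$ are bounded operators, $\Gamma(t)$ is unitarily equivalent to $\Gamma(0)$. Since $\operatorname{Tr}\Pi\bar\alpha$ is real, $N$ is constant. By (5), so is $\|\gamma\|_2^2+\|\alpha\|_2^2$.

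For states, (5) gives $\|\gamma\|_{H^n}^2+\|\alpha\|_{H^n}^2\le C\operatorname{Tr}\Lambda^n\gamma\Lambda^n$. The bounds above on the equation for $\gamma$ are thus linear in this trace. Grönwall's lemma gives global existence.

For data in $\mathcal X_2$ we can differentiate the energy. With $\mathcal J=\operatorname{Tr}\bar\Pi(h+M)\alpha$,

$$
\frac d{dt}(\mathcal E_\ell+\mathcal W_\ell)=2\operatorname{Tr}(h+M)\dot\gamma+2\operatorname{Re}\operatorname{Tr}\bar\Pi\dot\alpha=-4\operatorname{Im}\mathcal J+4\operatorname{Im}\mathcal J=0 .
$$

A general state in $\mathcal X_1$ is the limit of the states $(P\gamma P,P\alpha P)$, where $P$ projects onto a large ball of frequencies. Conservation follows by continuous dependence. ∎

## References

1. R. Adami, G. Dell'Antonio, R. Figari, A. Teta, The Cauchy problem for the Schrödinger equation in dimension three with concentrated nonlinearity, *Ann. Inst. H. Poincaré C* 20 (2003) 477.
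2. S. Albeverio, F. Gesztesy, R. Høegh-Krohn, H. Holden, *Solvable Models in Quantum Mechanics*, 2nd ed., AMS Chelsea (2005).
3. N. Benedikter, J. Sok, J. P. Solovej, The Dirac–Frenkel principle for reduced density matrices, and the Bogoliubov–de Gennes equations, *Ann. Henri Poincaré* 19 (2018) 1167; arXiv:1706.03082.
4. G. Bräunlich, C. Hainzl, R. Seiringer, Translation-invariant quasi-free states for fermionic systems and the BCS approximation, *Rev. Math. Phys.* 26 (2014) 1450012.
5. G. Bräunlich, C. Hainzl, R. Seiringer, On the BCS gap equation for superfluid fermionic gases, in *Mathematical Results in Quantum Mechanics (QMath12)*, World Scientific (2014).
6. G. Bruun, Y. Castin, R. Dum, K. Burnett, BCS theory for trapped ultracold fermions, *Eur. Phys. J. D* 7 (1999) 433.
7. A. Bulgac, Y. Yu, Renormalization of the Hartree–Fock–Bogoliubov equations in the case of a zero range pairing interaction, *Phys. Rev. Lett.* 88 (2002) 042504.
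8. C. Cacciapuoti, D. Finco, D. Noja, A. Teta, The point-like limit for a NLS equation with concentrated nonlinearity in dimension three, *J. Funct. Anal.* 273 (2017) 1762.
9. R. Carlone, M. Correggi, L. Tentarelli, Well-posedness of the two-dimensional nonlinear Schrödinger equation with concentrated nonlinearity, *Ann. Inst. H. Poincaré C* 36 (2019) 257.
10. Y. Castin, Exact scaling transform for a unitary quantum gas in a time dependent harmonic potential, *C. R. Physique* 5 (2004) 407.
11. M. Christ, A. Kiselev, Maximal functions associated to filtrations, *J. Funct. Anal.* 179 (2001) 409.
12. S. Giorgini, L. P. Pitaevskii, S. Stringari, Theory of ultracold atomic Fermi gases, *Rev. Mod. Phys.* 80 (2008) 1215.
13. M. Grillakis, M. Machedon, Pair excitations and the mean field approximation of interacting bosons, II, *Comm. Partial Differential Equations* 42 (2017) 24.
14. C. Hainzl, E. Lenzmann, M. Lewin, B. Schlein, On blowup for time-dependent generalized Hartree–Fock equations, *Ann. Henri Poincaré* 11 (2010) 1023.
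15. C. Hainzl, B. Schlein, Dynamics of Bose–Einstein condensates of fermion pairs in the low density limit of BCS theory, *J. Funct. Anal.* 265 (2013) 399.
16. A. J. Leggett, Diatomic molecules and Cooper pairs, in *Modern Trends in the Theory of Condensed Matter*, Springer (1980).
17. P. Meda, N. Pinamonti, D. Siemssen, Existence and uniqueness of solutions of the semiclassical Einstein equation in cosmological models, *Ann. Henri Poincaré* 22 (2021) 3965; arXiv:2007.14665.
18. M. Randeria, J.-M. Duan, L.-Y. Shieh, Bound states, Cooper pairing, and Bose condensation in two dimensions, *Phys. Rev. Lett.* 62 (1989) 981.
19. R. G. Scott, F. Dalfovo, L. P. Pitaevskii, S. Stringari, Dynamics of dark solitons in a trapped superfluid Fermi gas, *Phys. Rev. Lett.* 106 (2011) 185301.
20. B. Simon, *Trace Ideals and Their Applications*, 2nd ed., AMS (2005).
21. E. M. Stein, *Harmonic Analysis*, Princeton University Press (1993).
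22. K. Yajima, Existence of solutions for Schrödinger evolution equations, *Comm. Math. Phys.* 110 (1987) 415.
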